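\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}

\newcommand{\sX}{\mathscr X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\sEnd}{\underline{\mathrm{End}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{The Resolution Property via Coarse Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an algebraic stack with finite diagonal, of finite type over a noetherian ring, has the resolution property outside a closed substack of codimension at least three. In particular, all such surfaces are global quotient stacks, whether or not they are tame, normal or reduced. The main step holds in every dimension: a stack with finite inertia inherits the resolution property from its coarse moduli space.
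\end{abstract}
\maketitle

\section{Introduction}

A noetherian algebraic stack has the resolution property when each of its coherent sheaves receives a surjection from a vector bundle. Mathur \cite[Theorem 1]{M} proved this for separated tame Artin stacks of finite type over a field which are either curves or normal surfaces. We remove the tameness, the normality and the ground field, and we obtain a statement in every dimension.

\begin{Theorem}\label{T1}
Let $\sX$ be an algebraic stack with finite diagonal, of finite type over a separated noetherian algebraic space (for example, over any noetherian ring).
\begin{enumerate}
\item If $\dim\sX\le 2$, then $\sX$ has the resolution property, and hence is a global quotient stack.
\item In general, some open substack $\mathscr U\subset\sX$ containing all points of codimension $\le 2$ has the resolution property. It can be chosen to contain the preimage of any given affine open subscheme of the coarse moduli space.
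\end{enumerate}
\end{Theorem}

We first prove this for algebraic spaces (Theorem \ref{spaces}). The passage to stacks requires no restriction on the dimension, the singularities or the characteristic:

\begin{Theorem}\label{T2}
Let $\sX$ be an algebraic stack with finite inertia, of finite type over a noetherian algebraic space. If the coarse moduli space of $\sX$ has the resolution property, then so does $\sX$.
\end{Theorem}

In \cite{M}, Azumaya algebras are an ingredient in the proof of the resolution property. Here they are a consequence, and we obtain the following strengthening of \cite[Theorem 2]{M}.

\begin{Theorem}\label{T3}
Under the hypotheses of Theorem \ref{T2} we have $\Br(\sX)=\Br'(\sX)$. In particular this holds for $\sX$ as in Theorem \ref{T1}(1), and the substack in Theorem \ref{T1}(2) can be chosen with $\Br(\mathscr U)=\Br'(\mathscr U)$.
\end{Theorem}

Totaro \cite[Question 1]{Tot} asked whether noetherian stacks with quasi-finite and affine diagonal have the resolution property. For separated stacks of finite type over a noetherian ring, Theorem \ref{T1} answers this in dimension $\le 2$. In each higher dimension, Theorem \ref{T2} shows that the question is equivalent to its special case for algebraic spaces.

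In Theorem \ref{T1}(1), finite diagonal cannot be weakened to affine diagonal, because of non-torsion $\mathbf G_m$-gerbes \cite[Example 3.12]{EHKV}. Nor can it be weakened to finite inertia, because of the plane with doubled origin. We do not settle the case of non-separated surfaces whose diagonal is both quasi-finite and affine.

\medskip
\noindent\textbf{Previous results in the literature}: Separated surfaces without stabilizers were treated by Schr\"oer--Vezzosi \cite{SV}, Gross \cite{Gr2} and Mathur \cite[Theorem 41]{M}. Gross conjectured that separated schemes have the resolution property away from codimension three \cite[Conjecture 2.0.3]{Gr1}. Mathur and Schr\"oer \cite{MS} proved this for reduced excellent schemes, and asked in their introduction about stacks with finite diagonal. Theorem \ref{T1}(2) proves the conjecture for all separated noetherian schemes and algebraic spaces, and extends it to stacks. For Brauer classes away from codimension three, see \cite{M2}.

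The published special cases of Theorem \ref{T2} in arbitrary dimension mostly assume that the coarse space has an ample line bundle. They include $\mu_n$-gerbes (Gabber's theorem \cite{dJ}), further classes of gerbes \cite{M,OO,GHM}, and smooth separated Deligne--Mumford stacks \cite{KV,BHM,OO}. Unipotent gerbes over a base with the resolution property are studied in \cite{BHM}. Pardon \cite{Par} proved a topological analogue.

Like Mathur and Pardon, we look for a vector bundle modelled on the regular representations of the stabilizers. We also use the tensor product trick from Gabber's thesis \cite{Gab}, a cofinality argument from $K$-theory \cite{Gra,Th2}, and a gluing lemma of \cite{MS}. We use neither rigidification nor any case of $\Br=\Br'$. The main new ingredients are two operations (Lemmas \ref{cokernel} and \ref{selfext}) which change a vector bundle on an open substack in a controlled way near a point of the boundary.

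\medskip
\noindent\textbf{The structure of the paper}: The rest of this section fixes conventions. Section two develops regular vector bundles without tameness and recalls how to glue sheaves. Section three treats algebraic spaces and then proves Theorems \ref{T2} and \ref{T1}. Section four proves Theorem \ref{T3}.

\subsection{Conventions and Standard Facts}

All stacks are quasi-separated, and $E^n$ denotes the direct sum of $n$ copies of $E$. Throughout, $\sX$ has finite inertia and is of finite type over a noetherian algebraic space $S$.

By the Keel--Mori theorem (\cite{KM}, \cite[Theorem 6.12]{Ryd}) there is a coarse moduli space $\pi:\sX\to X$. The space $X$ is of finite type over $S$, and it is separated over $S$ if $\sX$ is. The map $\pi$ is a proper quasi-finite homeomorphism with finite diagonal. The functor $\pi_*$ preserves coherence, and both $X$ and $\pi_*$ commute with flat base change.

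Given $T\to X$, a sheaf \emph{over} $T$ means a sheaf on $\sX_T=\sX\times_XT$. We omit $\pi^*$ from the notation. For $x\in|X|$, let $X_x$ be the spectrum of the henselian local ring at $x$ \cite[Tag 0BGW]{St}, and put $\sX_x=\sX\times_XX_x$. The codimension of $x$, and of the point of $\sX$ above it, is $\dim X_x$.

\begin{Theorem}[{\cite[Theorem 1.1]{Tot}, \cite[Theorem 1.1]{Gr3}}]\label{TG}
A noetherian algebraic stack with affine stabilizers has the resolution property if and only if it admits a quasi-affine morphism to some $B\GL_r$. In that case it is a global quotient stack and its diagonal is affine.
\end{Theorem}

\begin{lemma}[{\cite[Tags 0ADD and 09NN]{St}}]\label{codim1}
On a separated noetherian algebraic space, any finite set of points of codimension $\le1$ lies in an affine open subscheme.
\end{lemma}

\section{Tools}

\subsection{Regular Vector Bundles}

\begin{lemma}\label{cover}
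For each $x\in|X|$ there is a finite flat surjection $q:Y\to\sX_x$ from a scheme. For any such $q$, the bundle $P=q_*\cO_Y$ satisfies $P\otimes E\cong P^{\rk E}$ for every vector bundle $E$ on $\sX_x$.
\end{lemma}

\begin{proof}
There is a quasi-finite flat surjection from an affine scheme $Y_0$ onto $\sX_x$ \cite[Tag 06MF]{St}. Since $X_x$ is henselian, the closed fiber of $Y_0$ lies in an open and closed subscheme $Y$ which is finite over $X_x$. The map $Y\to\sX_x$ is finite because $\pi$ has finite diagonal. Its image is open and contains the closed point, so it is surjective.

Any $Y$ as in the statement is finite over $X_x$, hence semi-local. So $q^*E$ is free, and $P\otimes E\cong q_*q^*E\cong P^{\rk E}$.
\end{proof}

If $P'$ comes from a second cover, then $P^{\rk P'}\cong P\otimes P'\cong (P')^{\rk P}$. Thus the following definition does not depend on the cover. It is our substitute for the regular bundles of \cite[Section 3.2]{M}.

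\begin{definition}
A vector bundle $E$ of constant rank on $\sX$ is \emph{regular} if for every $x\in|X|$ there are integers $a>0$ and $b\ge0$ with $E^a|_{\sX_x}\cong P^b$.
\end{definition}

\begin{proposition}\label{regular}
\leavevmode
\begin{enumerate}
\item Regularity is preserved by direct sums, duals, tensoring with any vector bundle of constant rank, and flat noetherian base change on $X$. If $q:Y\to\sX$ is a finite flat cover of constant degree by a scheme, then $q_*\cO_Y$ is regular.
\item If $E$ is regular, then $\pi_*\sHom(E,-)$ is exact on quasi-coherent sheaves. If also $\rk E>0$, then $E\otimes\pi_*\sHom(E,F)\to F$ is surjective for every quasi-coherent $F$.
\item If two terms of a short exact sequence of vector bundles are regular, then so is the third, and the sequence splits over every affine scheme flat over $X$.
\item If $E$ and $F$ are regular and $\rk E\le\rk F$, then $E$ is a direct summand of $F$ over each $X_x$. If the ranks are equal and $X$ is a scheme, then $E$ and $F$ are isomorphic Zariski-locally on $X$.
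\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $r=\rk P$. Dualizing $P\otimes P^\vee\cong P^r$ gives $(P^\vee)^r\cong P^r$. The other assertions follow from Lemma \ref{cover}, the functoriality of henselian local rings, and the stability of finite flat covers under base change.

(2) We may assume that $X=X_x$ and, after passing to multiples, that $E=P^\vee$. The functor $\Hom(P^\vee,F)=\Gamma(Y,q^*F)$ is exact and faithful, so $P^\vee$ is a projective generator.

(3) One of the outer terms is regular, so (2), applied to the sequence or its dual, gives the splitting. The endomorphism ring of a coherent sheaf on $\sX_x$ is finite over a henselian local ring. Hence these sheaves satisfy the Krull--Schmidt theorem. Regularity at $x$ says that the vector of multiplicities of the indecomposable summands is a rational multiple of that of $P$. This condition passes to the third term.

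(4) Comparing multiplicities gives the first assertion. If the ranks are equal, we get an isomorphism over $X_x$. When $X$ is a scheme, this isomorphism is congruent modulo $\mathfrak m_x$ to an element of the Zariski stalk of $\pi_*\sHom(E,F)$. That element is an isomorphism on the fiber over $x$, and hence over a neighborhood of $x$.
\end{proof}

\subsection{Regular Bundles over a Quasi-affine Base}

For a complex $F$ we write $Z^i(F)=\ker(F^i\to F^{i+1})$ and $Z(F)=\bigoplus_iZ^i(F)$. If $F$ is a bounded exact complex of regular bundles, then every $Z^i(F)$ is a regular bundle, by Proposition \ref{regular}(3) and descending induction. Moreover, there is an exact sequence
\begin{equation}\label{fold}
0\to Z(F)\to\bigoplus_iF^i\to Z(F)\to0.
\end{equation}

\begin{lemma}\label{complex}
Suppose $X$ is quasi-affine, and let $A$ and $G$ be regular bundles with $\rk G>0$. There is a bounded exact complex $F$, whose terms are finite sums of copies of $G$, such that $A$ is a direct summand of $Z(F)$.
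\end{lemma}

\begin{proof}
Cover $X$ by affine opens $X_{f_1},\dots,X_{f_n}$ with $f_i\in\Gamma(X,\cO)$. Call a bounded complex $C$ of finite sums of copies of $G$ \emph{$m$-good} if $A$ is a direct summand of $Z^0(C)$, and if $H^j(C)=0$ and $Z^j(C)$ is a regular bundle for $1\le j\le m$.

Coherent sheaves on $X$ are globally generated. So by Proposition \ref{regular}(2), every regular bundle is a quotient of a finite sum of copies of $G^\vee$. Dually, every regular bundle embeds in a finite sum of copies of $G$ with regular quotient. Iterating this, starting from $A$, gives an $n$-good complex $C^0\to\dots\to C^{n+1}$.

Now let $C$ be $m$-good with $m\ge1$, and put $f=f_m$. The surjection $d:C^0\to Z^1(C)$ splits over $X_f$. Clearing denominators gives $h:Z^1(C)\to C^0$ with $dh=f^N$ for some $N$. Let $C'$ be the cone of $f^N:C\to C$, so that
\[(C')^j=C^j\oplus C^{j+1},\qquad d(c,z)=(dc+f^Nz,-dz).\]
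Then $H^j(C')=0$ for $1\le j\le m-1$. For $0\le j\le m-1$ there are exact sequences
\[0\to Z^j(C)\to Z^j(C')\to Z^{j+1}(C)\to0,\]
and the one with $j=0$ is split by $z\mapsto(-hz,z)$. So $C'$ is $(m-1)$-good. It is exact over $X_f$, and over every open set over which $C$ is exact. After $n$ steps we reach a $0$-good complex which is exact everywhere.
\end{proof}

Let $K(\sX)$ be the Grothendieck group of regular bundles, with relations given by short exact sequences. The tensor product makes it a commutative ring, possibly without unit.

\begin{lemma}\label{Ktheory}
Suppose $X$ is quasi-affine. Let $G$ and $P$ be regular bundles of positive rank with $P\otimes P\cong P^{\rk P}$. Then some positive multiple of $[P]$ lies in the subgroup of $K(\sX)$ generated by the classes $[G^{\otimes i}]$, $i\ge1$.
\end{lemma}

\begin{proof}
By Proposition \ref{regular}(4), after clearing denominators, there are maps $\phi_1,\dots,\phi_n:P^{\rk G}\to G^{\rk P}$ such that each point has a neighborhood on which some $\phi_i$ is an isomorphism. The tensor product of these $n$ two-term complexes is exact. Hence the elements $p=[P]/\rk P$ and $g=[G]/\rk G$ of $K(\sX)\otimes\mathbf Q$ satisfy $(p-g)^n=0$. They also satisfy $p^2=p$.

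Adjoin a unit to this ring. Multiplying the first relation by $p$ and by $1-p$ gives $p(1-g)^n=0$ and $(1-p)g^n=0$. Choose $h\in\mathbf Q[t]$ with $h\equiv0\bmod t^n$ and $h\equiv1\bmod(1-t)^n$. Then $h(g)=p\,h(g)+(1-p)h(g)=p$, and $h$ has no constant term.
\end{proof}

\subsection{Gluing along Flat Neighborhoods}\label{gluing}

Let $U\subset X$ be open, with reduced complement $Z$. Let $Y\to X$ be a flat morphism from a noetherian scheme which is an isomorphism over $Z$. By \cite[Theorem B]{HR}, the category of quasi-coherent sheaves over $X$ is equivalent to the category of triples consisting of a sheaf over $U$, a sheaf over $Y$, and an isomorphism between them over $Y\times_XU$. The same holds for coherent sheaves and for vector bundles. We use this in two ways.

First, let $x$ be a generic point of $Z$. An \emph{elementary neighborhood} of $x$ is an \'etale map $j:V_1\to X$, with $V_1$ affine, such that $V_1\times_XZ\to Z$ is an open immersion whose image contains $x$. The scheme $X_x$ is the limit of these neighborhoods. Thus a coherent sheaf over $U$ and a coherent sheaf over $X_x$, identified over $X_x\times_XU$, can be spread out and glued to a coherent sheaf over the open subspace $U\cup j(V_1)$, for a suitable $V_1$.

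Second, suppose that $Z$ is affine with ideal $I$, and put $\widehat O=\varprojlim\Gamma(X,\cO/I^n)$. This ring is noetherian, and there is a flat map $\Spec\widehat O\to X$ which is an isomorphism over $Z$ \cite[Theorem 34]{M}. This gives the following result of Mathur and Schr\"oer \cite{MS}, whose short proof we include.

\begin{lemma}\label{twoaffine}
Let $X$ be a separated noetherian algebraic space with an affine open subscheme $U$ whose reduced complement is affine. Then $X$ has the resolution property.
\end{lemma}

\begin{proof}
Given a coherent sheaf $F$, choose surjections $\alpha:\cO^a\to F$ on $U$ and $\beta:\cO^b\to F$ on $\Spec\widehat O$. The fiber product of these two schemes over $X$ is affine, so on it each of $\alpha$ and $\beta$ factors through the other. Hence the maps $(\alpha,0)$, $(\alpha,\beta)$ and $(0,\beta)$ differ there by automorphisms of $\cO^{a+b}$. We may therefore glue $(\alpha,0)$ to $(0,\beta)$.
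\end{proof}

\section{The Resolution Property of Algebraic Spaces and Stacks}

\subsection{Separated Algebraic Spaces have the Resolution Property in Codimension Two}

\begin{Theorem}\label{spaces}
Let $X$ be a separated noetherian algebraic space and $U_0\subset X$ an affine open subscheme. Some open subspace containing $U_0$ and all points of codimension $\le2$ has the resolution property.
\end{Theorem}

As in \cite{MS}, we start from an open subspace to which Lemma \ref{twoaffine} applies. It misses finitely many points of codimension two. We cross these by forming extensions, in the spirit of \cite{SV,Gr2} and of Serre's construction of rank two bundles.

We may enlarge $U_0$ so that it is dense. Call an open subspace \emph{large} if it contains $U_0$ and all points of codimension $\le2$. Let $D=X\setminus U_0$, with its reduced structure. If $\zeta$ is a generic point of $D$, then $X_\zeta$ minus its closed point is affine and nonempty, so $\zeta$ has codimension one. By Lemma \ref{codim1} there is an affine open $U_1\subset X$ containing all generic points of $D$. Using prime avoidance and shrinking $U_1$, we may assume that $D\cap U_1$ is the zero set of a single function $f$.

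Let $\Sigma$ be the set of points of $D\setminus U_1$ which have codimension two in $X$. These are generic points of $D\setminus U_1$, so $\Sigma$ is finite.

\begin{proposition}\label{crossing}
Let $D'\subset D$ be a dense affine open containing $\Sigma$, and let $U$ be the open subspace $U_0\cup D'$. There is a large open $X'\supset U$ such that every coherent sheaf on $X'$ receives a map from a vector bundle which is surjective on $U$.
\end{proposition}

\begin{proof}
The space $U$ has the resolution property by Lemma \ref{twoaffine}. The points of codimension $\le2$ outside $U$ are generic points of $D\setminus D'$. They have codimension exactly two and lie in $U_1$. If there are none, take $X'=U$. Otherwise let $R$ be the semi-local ring of $U_1$ at these points.

The scheme $V^\circ=\Spec R\times_XU$ is the complement of the closed points of $\Spec R$, so it is quasi-affine of dimension one. It meets $D$ in finitely many points $\zeta_i$, which are generic points of $D$.

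\emph{Step 1: a local presentation.} By Theorem \ref{TG} there is a vector bundle $E$ of rank $r$ on $U$ whose classifying map $U\to B\GL_r$ is quasi-affine. This property passes to $E\oplus\det E^\vee$, because the corresponding quotient $\GL_{r+1}/\GL_r$ is affine. So we may assume that $\det E$ is trivial.

The bundle $E|_{V^\circ}$ is generated by $r+1$ sections, by Forster's argument \cite{For}. Indeed, on a quasi-affine scheme, prime avoidance gives a section which avoids prescribed proper subspaces of the fibers at finitely many points. So for $k\le r$ we can successively choose $k$ sections which have rank $k$ at the generic points and rank $\ge k-1$ everywhere. For $k=r$ the rank drops at only finitely many points, and one more section corrects these. Since $\det E$ is trivial, we get an exact sequence on $V^\circ$
\[0\to\cO\to\cO^{r+1}\to E\to0.\]
Let $\xi\in H^1(V^\circ,E^\vee)$ be its class.

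\emph{Step 2: polar parts.} For a vector bundle $F$ on $U$, let $\cH(F)$ be the first local cohomology sheaf of $F$ along $D'$. It is the cokernel of $F\to\iota_*\iota^*F$, where $\iota:U_0\to U$ is the inclusion. Quasi-coherent sheaves supported on the affine scheme $D'$ have no higher cohomology, so there is a natural map
\[\delta:\Gamma(U,\cH(F))=H^1_{D'}(U,F)\to H^1(U,F).\]
There is a compatible map $\delta$ on $V^\circ$. That one is surjective, because $V^\circ\setminus D=\Spec R_f$ is affine. The group $\Gamma(U,\cH(F))$ is a module over the ring $\widehat O$ attached to $D'\subset U$ in Section \ref{gluing}. Inverting the elements of $\widehat O$ which vanish at no $\zeta_i$ turns it into $\bigoplus_i\cH(F)_{\zeta_i}=\Gamma(V^\circ,\cH(F))$.

Choose $\eta\in\Gamma(V^\circ,\cH(E^\vee))$ with $\delta\eta=\xi$, and $N\ge1$ with $f^N\eta=0$. Let $\theta\in\Gamma(V^\circ,\cH(\cO))$ be the class of $f^{-N}$. Choose $a\in\widehat O$, vanishing at no $\zeta_i$, such that $a\eta$ and $a\theta$ extend to sections on $U$. Both $R$ and $\widehat O$ act on $\eta$ and $\theta$ through the artinian ring $Q=\prod_i\cO_{X,\zeta_i}/(f^N)$.

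\emph{Step 3: there are $t\in a\widehat O$ and $v$ in the Jacobson radical of $R$ with $tv=1$ in $Q$.} Let $\bar R$ be the image of $R$ in $Q$. Choose $u$ in the Jacobson radical of $R$ vanishing at no $\zeta_i$, so that $Q=\bar R[1/u]$. By the Krull--Akizuki theorem, the integral closure of $\bar R$ in $Q_{\mathrm{red}}=\prod k(\zeta_i)$ is a product of semi-local Dedekind domains. It is therefore cut out by finitely many discrete valuations $\nu_1,\dots,\nu_l$, at least one on each factor.

Each $\nu_k$ has a center on $D\setminus D'$. Since $D$ is separated, $\nu_k$ has no center on $D'$, so some function on $D'$ has a pole at $\nu_k$. Suppose $b$ has poles at $\nu_1,\dots,\nu_{k-1}$ but not at $\nu_k$, and $b'$ has a pole at $\nu_k$. Then $b^n+b'$ has poles at $\nu_1,\dots,\nu_k$ for $n\gg0$. By induction, some function on $D'$ has poles at all the $\nu_k$. Lift it to $b\in\widehat O$.

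The element $b$ is a unit in $Q$. After replacing $b$ by a power, $z=(bu)^{-1}$ is integral over $\bar R$ modulo nilpotents, and hence is integral over $\bar R$. So there is $c$ such that $u^{-c}\bar R$ contains $a^{-1}$ and all powers of $z$. Then $t=ab^{2c+1}$ satisfies $t^{-1}=a^{-1}z^{2c+1}u^{2c+1}\in u\bar R$, as required.

\emph{Step 4: two extensions.} Choose extensions of $t\eta$ and $t\theta$ to $U$. The class $\delta(t\theta)$ defines an exact sequence on $U$
\[0\to\cO\xrightarrow{s}W\to\cO\to0.\]
The common zeros of $v$ and $f$ in $\Spec R$ are exactly the closed points. On $V^\circ$ the class $\delta(t\theta)$ is, up to sign, the \v Cech cocycle $1/(vf^N)$, so there the sequence is the Koszul complex of $(v,f^N)$. That is, $W|_{V^\circ}$ has a basis $w_1,w_2$ with $s=vw_1+f^Nw_2$.

Next, the class $\delta(t\eta\otimes s)\in H^1(U,E^\vee\otimes W)$ defines an exact sequence on $U$
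\[0\to W\to E'\to E\to0.\]
On $V^\circ$ we have $t\eta\otimes s=\eta\otimes w_1$. So the class restricts to $(\xi,0)$, and $E'|_{V^\circ}\cong\cO^{r+1}\oplus\cO$.

Since $W$ and $E'$ are free on $V^\circ$, they extend to vector bundles on a large open $X'\supset U$. After shrinking $X'$, the section $s=vw_1+f^Nw_2$ extends too, and its zero set is exactly $X'\setminus U$.

\emph{Step 5: generation.} Let $H=\GL_2\times\GL_{r+2}$, and let $T\to U$ be the $H$-torsor of frames of $W$ and $E'$. The inclusion $W\to E'$ defines a map from $T$ to the quasi-affine $\mathbf Z$-scheme $M$ of $(r+2)\times2$ matrices of rank two. Taking cokernels gives a separated representable map $M\to B\GL_r$. The composite equals $T\to U\to B\GL_r$, which is quasi-affine. Hence $T\to M$ is quasi-affine. So $T$ is quasi-affine, and so is the morphism $U\to BH$.

The stack $BH$ has the resolution property by Theorem \ref{TG}. It follows that every coherent sheaf on $U$ is a quotient of a vector bundle pulled back from $BH$. Such bundles extend to $X'$.

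Finally, let $F$ be coherent on $X'$. Choose a vector bundle $L$ on $X'$ and a surjection $L|_U\to F|_U$. It extends to a map $I^nL\to F$ for some $n$, where $I$ is the image of $s^\vee:W^\vee\to\cO$. Compose this with the surjection $(W^\vee)^{\otimes n}\otimes L\to I^nL$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{spaces}}]
Points of $D$ of codimension $\le2$ in $X$ have codimension $\le1$ in $D$. By Lemma \ref{codim1} there is a dense affine open $D'\subset D$ containing $\Sigma$. There is also a second one, $D''$, containing $\Sigma$ and the finitely many points of $D\setminus D'$ of codimension two in $X$. Let $X'$ and $X''$ be the corresponding opens from Proposition \ref{crossing}.

The open subspace $X'\cap X''\cap(U_0\cup D'\cup D'')$ is large. Any coherent sheaf on it extends to $X$, and the two maps provided by the proposition are jointly surjective on it.
\end{proof}

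\subsection{The Resolution Property Ascends from the Coarse Moduli Space}

Theorem \ref{T2} will follow from a more precise statement.

\begin{Theorem}\label{existence}
If $X$ has the resolution property, then $\sX$ carries a regular vector bundle of positive rank.
\end{Theorem}

The proof is by noetherian induction, and we fix notation for the inductive step. Assume that $X$ has the resolution property; so does every open subspace. Let $U\subset X$ be an open subspace over which there is a regular bundle of positive rank, and let $x$ be a generic point of $X\setminus U$. Put $V=X_x$ and $V^\circ=V\times_XU$. Thus $V^\circ$ is the punctured spectrum, which is quasi-affine. We assume for now that it is nonempty.

\begin{definition}
A regular bundle $A$ over $V^\circ$ is \emph{liftable} if $A^n$ is the pullback of a regular bundle over $U$ for some $n\ge1$.
\end{definition}

Direct sums and tensor products of liftable bundles are liftable, and $A$ is liftable as soon as some $A^n$ with $n\ge1$ is. Our goal is to show that the bundle $P$ of Lemma \ref{cover} is liftable. The next two lemmas are the only places where we use the resolution property of $X$.

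\begin{lemma}\label{cokernel}
Let $0\to A\xrightarrow{\phi}B\to C\to0$ be an exact sequence of regular bundles over $V^\circ$. If $A$ and $B$ are liftable, then $C^N\oplus B$ is liftable for every $N\ge1$.
\end{lemma}

\begin{proof}
After replacing the sequence by a multiple, we may assume that $A$ and $B$ come from regular bundles $\tilde A$ and $\tilde B$ over $U$. Put $\cH=\pi_*\sHom(\tilde A,\tilde B)$.

The sequence splits locally on the quasi-affine scheme $V^\circ$. So $\cH|_{V^\circ}$ is generated by finitely many global sections of the form $\psi\phi$, with $\psi$ an endomorphism of $B$. Let $H_0\subset\Hom(A,B)$ be the $\Gamma(V,\cO)$-submodule generated by these sections and $\phi$. It defines a coherent sheaf on $V$ which restricts to $\cH|_{V^\circ}$.

By Section \ref{gluing}, $\cH$ and $H_0$ glue to a coherent sheaf on an open subspace containing $U$ and $x$. Choose a surjection onto this sheaf from a vector bundle $W$. After adding trivial summands which map to zero, we may assume that $W$ has constant rank $m+1\ge2$ and that $W|_V$ has a basis $w_0,\dots,w_m$ with $w_0\mapsto\phi$. For $i\ge1$ we then have $w_i\mapsto\psi_i\phi$ for some $\psi_i$.

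The map $W|_U\to\cH$ corresponds to a map $\Phi:\tilde A\to\tilde B\otimes W^\vee$. Multiplication by $\Phi$ gives maps over $U$
\[\Phi_d:\tilde A\otimes\Sym^dW^\vee\to\tilde B\otimes\Sym^{d+1}W^\vee.\]
At a geometric point of $\sX_U$, the map $\Phi$ is a matrix of linear forms on the fiber of $W$. By Proposition \ref{regular}(4) and the surjectivity of $W|_U\to\cH$, some value of this matrix is injective. So it has a nonzero maximal minor, and it is injective on vectors of polynomials. Thus $\Phi_d$ is injective on every fiber. Its cokernel is a vector bundle, which is regular by Proposition \ref{regular}(3).

Over $V^\circ$, let $t_0,\dots,t_m$ be the basis dual to the $w_i$. Then $\Phi_d=\Psi\circ(\phi\otimes1)$, where
\[\Psi=t_0+\sum_{i\ge1}\psi_it_i:\ B\otimes\Sym^dW^\vee\to B\otimes\Sym^{d+1}W^\vee.\]
Since $\Psi$ is monic in $t_0$, it is split injective, and the terms not involving $t_0$ form a complement to its image. Therefore
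\[\operatorname{coker}(\Phi_d)|_{V^\circ}\cong C^{\binom{d+m}{m}}\oplus B^{\binom{d+m}{m-1}}.\]
The ratio of the two exponents is $(d+1)/m$. Take $d=Nm-1$.
\end{proof}

Lemma \ref{cokernel} makes the proportion of the unwanted summand $B$ as small as we like, but never zero. The second operation leaves no such remainder.

\begin{lemma}\label{selfext}
Let $0\to A\to B\to A\to0$ be an exact sequence of regular bundles over $V^\circ$. If $A$ is liftable, then so is $B$.
\end{lemma}

\begin{proof}
We may assume that $A$ comes from a regular bundle $\tilde A$ over $U$. Put $\cB=\pi_*\sEnd(\tilde A)$. The local splittings of the sequence form a torsor, with class $\xi\in H^1(V^\circ,\cB)$. This class is defined on $V_1^\circ=V_1\times_XU$ for some elementary neighborhood $j:V_1\to X$. Replace $X$ by $U\cup j(V_1)$. The diagonal of $X$ is affine by Theorem \ref{TG}, so $j$ is affine and $\cA=j_*\cO_{V_1}$ is a flat $\cO_X$-algebra. All cohomology below is \'etale.

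\emph{Step 1: the exterior powers of $\cA$.} Each $\Lambda^k\cA$ is flat. If $k$ exceeds the degrees of the fibers of $j$, then all fibers of $\Lambda^k\cA$ vanish, and hence $\Lambda^k\cA=0$ because $X$ is noetherian.

We claim that for every quasi-coherent sheaf $F$ on $X$,
\[H^i(X,F\otimes\Lambda^k\cA)=0\qquad(i,k\ge1).\]
The antisymmetrization map $\Lambda^k\cA\to\cA^{\otimes k}$ is injective: this holds for free modules, and so for flat modules by Lazard's theorem. Its image is the image of the operator $\sum\operatorname{sgn}(\sigma)\sigma$, so it is a module over the invariant algebra $\cA_k=(\cA^{\otimes k})^{S_k}$. The $k$-fold fiber power of $V_1$ over $X$ is affine. It is finite and surjective over the noetherian space $\Spec_X\cA_k$, which is therefore affine by Chevalley's theorem \cite[Tag 07VP]{St}. Since $F\otimes\Lambda^k\cA$ is an $\cA_k$-module, the claim follows.

Take $F$ to be a quasi-coherent extension of $\cB$. The Mayer--Vietoris sequence for $U$ and the affine scheme $V_1$ now gives
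\begin{equation}\label{MV}
H^i(U,\cB\otimes\Lambda^k\cA)\xrightarrow{\ \sim\ }H^i(V_1^\circ,\cB\otimes\Lambda^k\cA)\qquad(i,k\ge1).
\end{equation}

\emph{Step 2: extending a torsor.} For a quasi-coherent sheaf $L$ on $X$, consider the sheaf of groups on $U$
\[\cG_L=1+\bigoplus_{k\ge1}\cB\otimes\Lambda^kL\ \subset\ (\cB\otimes\Lambda^\bullet L)^\times.\]
The group $\cG_\cA$ has a finite central series with quotients $\cB\otimes\Lambda^k\cA$.

We claim that $H^1(U,\cG_\cA)\to H^1(V_1^\circ,\cG_\cA)$ is surjective. Let $1\to\mathcal N\to\cG'\to\cG''\to1$ be one of the central extensions in the series, and assume the claim for $\cG''$. Given a $\cG'$-torsor $\tau$ on $V_1^\circ$, the induced $\cG''$-torsor comes from a torsor on $U$. The obstruction to lifting the latter to $\cG'$ lies in $H^2(U,\mathcal N)$. It vanishes on $V_1^\circ$, and hence vanishes by \eqref{MV}. On $V_1^\circ$, a lift differs from $\tau$ by an element of $H^1(V_1^\circ,\mathcal N)$, and \eqref{MV} allows us to correct this difference on $U$. The claim follows by induction.

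Let $e\in\Gamma(X,\cA)$ be the unit of the algebra, viewed in $\Lambda^1\cA$. Since $e\wedge e=0$, the map $b\mapsto1+b\otimes e$ is a homomorphism $\cB\to\cG_L$ for every subsheaf $L\subset\cA$ containing $e$. We have shown that the image of $\xi$ in $H^1(V_1^\circ,\cG_\cA)$ comes from $U$. Now $\cA$ is the union of its coherent subsheaves, and non-abelian $H^1$ commutes with filtered colimits on $U$ and on $V_1^\circ$. So there are a coherent $L\subset\cA$ containing $e$ and a $\cG_L$-torsor $\tau$ on $U$ whose restriction to $V_1^\circ$ is induced by $\xi$.

\emph{Step 3: twisting.} Choose a vector bundle $W$ of constant rank $r$ on $X$ and a surjection $W^\vee\to L^\vee$. Dualizing gives $L\to W$; let $w$ be the image of $e$. The counit $j^*\cA\to\cO_{V_1}$ restricts to a linear form on $j^*L$ with value $1$ on $e$. This form lifts to a section of $j^*W^\vee$, because $V_1$ is affine. Hence $w$ is part of a basis of $W|_V$.

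The group $\cG_L$ acts on $\tilde A\otimes\Lambda^\bullet W$ by left multiplication. Let $E$ be the twist of this bundle by $\tau$. It is an iterated extension of the bundles $\tilde A\otimes\Lambda^kW$, so it is regular.

Over $V^\circ$, the bundle $A\otimes\Lambda^\bullet W$ is a sum of $2^{r-1}$ copies of $A\oplus Aw$. On each copy, $1+b\otimes w$ acts by $(a,a')\mapsto(a,a'+ba)$. The twist of $A\oplus Aw$ by $\xi$ is the extension $B$. Thus $E|_{V^\circ}\cong B^{2^{r-1}}$.
\end{proof}

\begin{proposition}\label{Pliftable}
The restriction to $V^\circ$ of the bundle $P$ of Lemma \ref{cover} is liftable.
\end{proposition}

\begin{proof}
All bundles in this proof are regular bundles over $V^\circ$.

\emph{Step 1: cycles.} Suppose that $D$ and $H=G\oplus D$ are liftable, and let $F$ be a bounded exact complex of finite sums of copies of $G$. We claim that $Z(F)\oplus H^n$ is liftable for some $n\ge0$.

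Suppose $Z^i(F)\oplus H^n$ is liftable, as it is for $i\ll0$, and write $F^i=G^m$. The first two terms of the exact sequence
\[0\to Z^i(F)\oplus D^m\oplus H^n\to H^{m+n}\to Z^{i+1}(F)\to0\]
are liftable. So $Z^{i+1}(F)\oplus H^{m+n}$ is liftable by Lemma \ref{cokernel}. The claim follows by induction and summing over $i$.

\emph{Step 2: $P$ is stably liftable.} By our assumption on $U$ there is a liftable bundle $G$ of positive rank. Lemma \ref{complex} and Step 1, with $D=0$, show that every bundle is a direct summand of a liftable one.

We now argue as in the cofinality theorems of \cite{Gra,Th2}. Write $A\sim A'$ if $A\oplus D\cong A'\oplus D'$ for some liftable $D$ and $D'$. By the previous paragraph, the equivalence classes form an abelian group $M$ under direct sum. Given an exact sequence $0\to A\to B\to C\to0$, choose $A'$ such that $D=A\oplus C\oplus A'$ is liftable. Then $B\oplus A'\oplus D$ is an extension of $D$ by $D$, so it is liftable by Lemma \ref{selfext}. Hence $B\oplus A'\sim0\sim A\oplus C\oplus A'$, and so $B\sim A\oplus C$.

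We thus obtain a homomorphism $K(\sX_{V^\circ})\to M$, and it kills every $[G^{\otimes i}]$ with $i\ge1$. By Lemma \ref{Ktheory} it kills a positive multiple of $[P]$. After replacing $P$ by a multiple, there is a liftable $D$ such that $H=P\oplus D$ is liftable.

\emph{Step 3: removing $D$.} By Lemma \ref{complex} there is a bounded exact complex $F$ of finite sums of copies of $P$ with $Z(F)\cong A\oplus H$ for some $A$. The bundle $A$ is regular by Proposition \ref{regular}(3). By Step 1, $A\oplus H^n$ is liftable for some $n\ge1$. Apply Lemma \ref{cokernel}, with $N=n$, to the split sequence
\[0\to H^n\to A\oplus H^n\to A\to0.\]
It shows that $A^{n+1}\oplus H^n$ is liftable. Adding $H$, we see that $Z(F)^{n+1}$ is liftable, and hence so is $Z(F)$.

Finally, apply Lemma \ref{selfext} to the sequence \eqref{fold}. It shows that $\bigoplus_iF^i$ is liftable, and this is a nonzero sum of copies of $P$.
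\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{existence}}]
Let $U\subset X$ be maximal among the open subspaces over which there is a regular bundle of positive rank. Suppose $U\ne X$, and choose $x$, $V$ and $P=q_*\cO_Y$ as above. There are $n\ge1$ and a regular bundle $E$ over $U$, of rank $n\rk P$, which is isomorphic to $P^n$ over $V^\circ$. This is Proposition \ref{Pliftable} if $V^\circ$ is nonempty. If $V^\circ$ is empty, we only have to match the ranks.

Spread out the cover $q$ and this isomorphism to an elementary neighborhood $j:V_1\to X$, and glue. We obtain a vector bundle over $U\cup j(V_1)$. For each point $z$ of this space outside $U$, the map $X_z\to X$ factors through $V_1$. So the bundle is regular, contradicting the maximality of $U$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Let $E$ be a regular bundle of positive rank, which exists by Theorem \ref{existence}. Given a coherent sheaf $F$ on $\sX$, choose a vector bundle $W$ on $X$ and a surjection $W\to\pi_*\sHom(E,F)$. Then $E\otimes W\to F$ is surjective by Proposition \ref{regular}(2).
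\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
The coarse space $X$ is separated and noetherian. Let $\mathscr U$ be the preimage of the open subspace provided by Theorem \ref{spaces}. It has the resolution property by Theorem \ref{T2}, which proves (2). If $\dim\sX\le2$, then $\mathscr U=\sX$, and it is a global quotient stack by Theorem \ref{TG}.
\end{proof}

\section{Consequences for the Brauer Map}

Recall that $\Br'(\sX)$ is the torsion subgroup of $H^2(\sX,\mathbf G_m)$, and that $\Br(\sX)\subset\Br'(\sX)$ consists of the classes of Azumaya algebras.

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
Let $\alpha\in\Br'(\sX)$ be killed by $n$. By the fppf Kummer sequence, $\alpha$ comes from a $\mu_n$-gerbe $\mathscr Y\to\sX$. The stack $\mathscr Y$ is of finite type over $S$, has finite inertia, and has coarse space $X$. By Theorem \ref{existence} it carries a regular bundle $E$ of positive rank.

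Let $q$ be a cover of $\mathscr Y_x$ as in Lemma \ref{cover}. Since the source of $q$ is a scheme, $\mu_n$ acts freely on the geometric fibers of $q$. So all characters of $\mu_n$ occur with the same multiplicity in the fibers of $q_*\cO$, and therefore in those of $E$. The weight one summand of $E$ is thus a twisted vector bundle of constant rank $(\rk E)/n>0$. By \cite[Theorem 23]{M}, the existence of such a bundle implies that $\alpha\in\Br(\sX)$.

The remaining assertions follow, because the stacks constructed in the proof of Theorem \ref{T1} have coarse spaces with the resolution property.
\end{proof}

\end{document}
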